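\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainintro}{Theorem \ref{main}}
\newtheorem*{distintro}{Theorem \ref{distortion}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\SMCG}{\mathrm{SMCG}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sp}{\mathrm{Sp}}
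\newcommand{\St}{\mathcal{P}^1}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Monodromy and symplectomorphisms of the cubic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a diffeomorphism of the cubic threefold is isotopic to a symplectomorphism if and only if it is isotopic to the monodromy of a loop of smooth cubics.
This answers three questions of Randal-Williams for the cubic.
The proof uses Getzler's relation for the genus~$1$ Gromov-Witten invariants of a mapping torus, and a count of conics modulo~$3$.
\end{abstract}

\section{Introduction}
A loop in the space $\mathcal U_d$ of smooth hypersurfaces of degree $d$ in $\PP^4$ determines a diffeomorphism of such a hypersurface $X_d$, up to isotopy.
Beauville \cite{beamon} determined how these monodromies act on cohomology.

Later Kreck and Su \cite{krecksu} computed the whole mapping class group of $X_d$.
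For $d\geq3$ it contains infinitely many classes that act trivially on cohomology.
Up to a finite group these are detected by the \emph{distortion} of the first Pontryagin class, an invariant that goes back to Sullivan.
Hain \cite{hain} used this to explain why the monodromies form a subgroup of infinite index, and Randal-Williams \cite{rw} determined this subgroup exactly.

Every monodromy can be made to preserve the Fubini-Study form, so we have maps
\[\pi_1(\mathcal U_d)\longrightarrow\pi_0\Symp(X_d)\longrightarrow\pi_0\Diff^+(X_d).\]
In the introduction of \cite{rw}, following discussions with Keating and Smith, Randal-Williams asks four questions about the middle group.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Does it preserve the quadratic form $\mu$ on $\pi_3(X_d)$ that is preserved by monodromy?
\item Does the distortion vanish for symplectomorphisms?
\item Do $\pi_1(\mathcal U_d)$ and $\pi_0\Symp(X_d)$ have the same image in $\pi_0\Diff^+(X_d)$?
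\item Is $\pi_1(\mathcal U_d)\to\pi_0\Symp(X_d)$ surjective?
\end{enumerate}
The obvious obstructions are of no help: every orientation-preserving diffeomorphism of $X_d$ preserves the symplectic class and the homotopy class of the almost complex structure \cite{rw}.

Recently Smith and Ward \cite{smithward} used an invariant of McDuff \cite{mcduff} to find diffeomorphisms of $S^2\times X_3$ that act trivially on cohomology and preserve the almost complex structure up to homotopy, but are not isotopic to symplectomorphisms.
Their examples and their invariant use the factor $S^2$.

Our main result is a positive answer to (i), (ii) and (iii) for the cubic:
\begin{mainintro}
The groups $\pi_1(\mathcal U_3)$ and $\pi_0\Symp(X_3)$ have the same image in $\pi_0\Diff^+(X_3)$.
\end{mainintro}
Most of the work goes into (ii).
\begin{distintro}
A symplectomorphism of the cubic threefold that acts trivially on cohomology has distortion zero.
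\end{distintro}

We use the fiberwise Gromov-Witten invariants of the mapping torus.
Invariants of families were applied to symplectomorphism groups by Seidel \cite{seidel} and by L\^e and Ono \cite{leono}.
Our starting point is that the distortion is itself such an invariant, of genus~$1$ and degree~$0$.
We assume that it is nonzero and reconstruct invariants of higher degree from tautological relations, in the manner of Kontsevich-Manin \cite{km} and Getzler \cite{getzler}.
As in the work of Hu \cite{hu}, the monodromy group reduces the odd cohomology to very few variables.
In degree~$3$ the equations become inconsistent.

After this the results of \cite{rw} leave an ambiguity of order $3$.
We remove it by showing that a certain secondary Steenrod operation vanishes on every family of conics.
This part is close in spirit to \cite{mcduff} and \cite{smithward}, as it uses more of the evaluation map than its effect on homology.

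We do not answer (iv), and we prove nothing about the degrees $d\geq4$.

\section{Conventions}
We write $X$ for a smooth cubic threefold, $\omega$ for its Fubini-Study form and $H$ for the hyperplane class.
We have $\int_XH^3=3$, $c_1=2H$, $c_2=4H^2$ and $p_1=-4H^2$.
The space $V:=H^3(X,\C)$ is symplectic of dimension $10$.
Cohomology has complex coefficients in Sections \ref{sec:gw} to \ref{sec:g1}, and is \v Cech cohomology with coefficients in $\Z/3$ in Section \ref{sec:conics}, unless we say otherwise.

\section{The mapping class group}
In this section we collect the topological results that we need.
Let $\MCG:=\pi_0\Diff^+(X)$, let $\Mon\subset\MCG$ be the image of $\pi_1(\mathcal U_3)$, and let $\SMCG\subset\MCG$ be the subgroup that acts trivially on $\pi_3(X)$.

Let $\varphi$ be a diffeomorphism that acts trivially on cohomology, for example an element of $\SMCG$.
Let $M\to S^1$ be its mapping torus and let $\theta$ be the generator of $H^1(S^1,\Z)$.
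The class $H$ extends uniquely to $M$.
The \emph{distortion} $\Delta(\varphi)\in H^3(X,\Z)$ is defined by
\[p_1(M)=-4H^2+\theta\,\Delta(\varphi).\]
It is additive in $\varphi$ and equivariant for conjugation by $\MCG$.

\begin{theorem}[\cite{beamon}, \cite{krecksu}, \cite{rw}; see Theorem A and Sections 2 and 3 of \cite{rw}]
\label{topology}\
\begin{enumerate}[label=\roman*),itemsep=0pt]
\item The image of $\MCG$ in $\mathrm{Aut}(H^3(X,\Z))$ is $\Sp(10,\Z)$. The image of $\Mon$ has finite index in it.
\item The map $\frac14\Delta:\SMCG\to H^3(X,\Z)$ is surjective and has a finite kernel $K$.
\item There is a crossed homomorphism $\delta:\MCG\to H^3(X,\Z)$ that equals $\frac12\Delta$ on the classes that act trivially on cohomology.
\item The subgroup $\Stab:=\delta^{-1}(0)$ contains $K$ and preserves $\mu$. It contains $\Mon$ with index $3$.
\end{enumerate}
\end{theorem}

\section{Gromov-Witten theory}
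\label{sec:gw}
\subsection{Invariants of a mapping torus}
Now let $\varphi$ be a symplectomorphism that acts trivially on cohomology, and let $R:=H^*(S^1)=\C[\theta]$.
Every $\alpha\in V$ has a unique extension to $M$ with $\alpha H^2=0$.
Then also $\alpha H=0$, because multiplication by $H$ is injective on $H^5(M)$.
Since $H^6(M)=H^6(X)$, these extensions and the powers of $H$ give an isomorphism of $R$-algebras
\[H^*(M)\cong R\otimes H^*(X).\]
We use the $R$-valued pairing $(a,b):=\frac13\int_{M/S^1}ab$.

The spaces of stable maps to the fibers of $M$ carry virtual fundamental classes in every genus.
They are constructed in \cite[Section 3]{leono}, which is the construction of \cite{fo} with a parameter.
They define $R$-multilinear Gromov-Witten classes with values in $R\otimes H^*(\Mb_{g,n})$, which reduce modulo $\theta$ to those of $X$.
We use the Kontsevich-Manin axioms \cite{km,fo} in their fiberwise form:
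\begin{itemize}[itemsep=0pt]
\item The symmetry, grading, unit and divisor axioms are unchanged, with $\theta$ of degree $1$.
\item The splitting and genus reduction axioms hold with the class of the diagonal in $M\times_{S^1}M$. As $H^*(M)$ is free over $R$, this class is the inverse of the pairing $\int_{M/S^1}ab$.
\item The constant maps form the space $\Mb_{g,n}\times M$, with obstruction bundle $\mathbb E^\vee\boxtimes T_{M/S^1}$.
\end{itemize}

To avoid signs we extend scalars to a Grassmann algebra on infinitely many generators and only insert even elements.
We write such an element as
\[t_0+tH+xH^2+zH^3+y,\]
where $y$ is a combination of elements of $V$ with odd coefficients.
The pairing is symmetric on even elements, and we put $s:=\frac12(y,y)$.

Let $F$ be one third of the genus~$0$ potential and let $G$ be the genus~$1$ potential. Then
\begin{equation}
\label{shape}
\begin{aligned}
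F&=\tfrac12t_0^2z+t_0tx+\tfrac16t^3+t_0s+\Phi, & \Phi&=\sum_{k\geq1}\Phi_k,\quad \Phi_k=e^{kt}f_k(x,z,y),\\
G&=-\tfrac12t+(\ell,y)+\sum_{k\geq1}G_k, & G_k&=e^{kt}g_k(x,z,y).
\end{aligned}
\end{equation}
Here $f_k$ and $g_k$ are homogeneous of weight $2k$, if $x,z,y,\theta$ have weights $1,2,\frac12,-\frac12$.
The degree~$0$ part of $G$ is $-\frac1{24}\int_{M/S^1}c_2(T_{M/S^1})(tH+y)$.
From $p_1=c_1^2-2c_2$ we get
\begin{equation}
\label{ell}
\ell=\tfrac1{16}\theta\,\Delta(\varphi).
\end{equation}

\subsection{Tautological relations}
\begin{notation}
Variables in subscripts denote partial derivatives, and $G(Y_1,\ldots,Y_n)$ is the $n$-th derivative of $G$ evaluated on the vectors $Y_i$.
We write $\nabla$ and $\Box$ for the gradient and the Laplacian of the pairing, and $\nabla_y$ and $\Box_y$ for their parts along $V$.
For functions that do not depend on $t_0$ we have
\begin{align*}
\nabla A&=A_z+A_xH+A_tH^2+\nabla_yA,\qquad\qquad \Box A=2A_{tx}+\Box_yA,\\
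\br{A,B}&:=(\nabla A,\nabla B)=A_tB_x+A_xB_t+(\nabla_yA,\nabla_yB),\\
(\nabla^2A,\nabla^2B)&=A_{tt}B_{xx}+A_{xx}B_{tt}+2A_{tx}B_{tx}\\
&\qquad+2(\nabla_yA_t,\nabla_yB_x)+2(\nabla_yA_x,\nabla_yB_t)+(\nabla_y^2A,\nabla_y^2B).
\end{align*}
The \emph{degree $k$ part} of an expression is its coefficient of $e^{kt}$.
\end{notation}

The quantum product is defined by $(a\circ b,c)=F(a,b,c)$.
The WDVV relation on $\Mb_{0,4}$ says that $(a\circ b,c\circ d)$ is symmetric in its four arguments.

We use Getzler's relation on $\Mb_{1,4}$ \cite{getzler} in the form given by Dubrovin and Zhang \cite{dz}.
Let $U$ be a constant even vector and let $D$ be the derivative along $U$.
Then $T_1+\cdots+T_7=0$, where
\begin{equation}
\label{getzler}
\begin{gathered}
T_1=3G(U\circ U,U\circ U),\qquad T_2=-4G(U\circ U\circ U,U),\\
T_3=-F(U\circ U,U,U,\nabla G),\qquad T_4=2G(U\circ\nabla D^3F),\\
T_5=\tfrac16(\nabla D^3F,\nabla\Box DF),\quad T_6=\tfrac1{24}(\nabla D^4F,\nabla\Box F),\quad T_7=-\tfrac14(\nabla^2D^2F,\nabla^2D^2F).
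\end{gathered}
\end{equation}
Both equations are formal consequences of the splitting and genus reduction axioms, so they hold over $R$.
They are not affected by dividing both the potential and the pairing by $3$.

\subsection{Invariants of the cubic}
The small quantum product of $X$ is given by $H\circ H=H^2+6Q$, $H\circ H^2=H^3+15QH$ and $H\circ H^3=6QH^2+36Q^2$, where $Q=e^t$ \cite{beaq}.
This means that modulo $\theta$
\begin{equation}
\label{initial}
f_{1,z}=6,\qquad f_{1,xx}=15,\qquad f_{2,zz}=18.
\end{equation}
The remaining initial values come from the geometry of lines and conics.

\begin{lemma}
\label{geometry}
The following hold modulo $\theta$.
\begin{enumerate}[label=\roman*),itemsep=0pt]
\item The part of $f_1$ of degree $4$ in $y$ is nonzero.
\item The polynomial $f_2$ has degree at most $4$ in $y$.
\item We have $g_1=0$ and $g_2=-\frac14f_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
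A genus~$0$ invariant is the integral over $[\Mb_{0,0}(X,k)]^{\mathrm{vir}}$ of the product of the classes obtained by integrating the insertions over the universal curve.
For an insertion in $V$ this class is pulled back from the intermediate Jacobian along the Abel-Jacobi map.
The lines form a smooth surface whose Abel-Jacobi image $S$ is again a surface \cite{cg}.
The square of an ample class is nonzero on it, which gives i).
A connected cycle of degree $2$ is either twice a line or residual to a line in a plane section.
So the Abel-Jacobi image of $\Mb_{0,0}(X,2)$ lies in translates of the images of $S$ under multiplication by $2$ and by $-1$.
It has complex dimension at most $2$, which gives ii).

For iii) we use Zinger's formula \cite[Theorem 1.1]{zinger}.
It says that for a threefold the standard genus~$1$ invariant in class $\beta$ is the reduced one plus $(2-c_1\cdot\beta)/24$ times the genus~$0$ invariant.
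The reduced moduli space consists of the maps that do not contract the minimal genus~$1$ subcurve, and of those that do but whose adjacent nonconstant branches have linearly dependent derivatives.
In degree $1$ it is empty.
In degree $2$ all its maps have a line as image, so its image in $X^n$ has dimension at most $n+2$.
This is less than the virtual dimension $n+4$.
So the reduced invariants vanish in both degrees.
\end{proof}

\section{Reconstruction using symmetry}
\begin{definition}
A \emph{formal solution} consists of $\ell\in\theta V$ and polynomials $f_k,g_k$ over $R$ of weight $2k$, for $k\leq3$.
We require that they reduce modulo $\theta$ to those of $X$, and that the series (\ref{shape}) satisfy the WDVV equation and Getzler's equation in degrees at most $3$.
It is \emph{symmetric} if the $f_k$ and $g_k$ are polynomials in $x,z,s$ and $L:=(\ell,y)$ that give a formal solution for every $\ell\in\theta V$.
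\end{definition}

\begin{lemma}
\label{symmetric}
If there is a formal solution with $\ell\neq0$, then there is a symmetric formal solution.
\end{lemma}
\begin{proof}
The potentials of $X$ are invariant under monodromy.
By Theorem \ref{topology} i) the monodromy is Zariski dense in $\Sp(V)$, so they are invariant under $\Sp(V)$.
Since $\theta^2=0$, the coefficients of $\theta$ in the formal solutions form a finite-dimensional representation of $\Sp(V)$.
Taking $\ell$ defines an equivariant map to the irreducible representation $\theta V$.
If this map is nonzero it has an equivariant section.
By the first fundamental theorem of invariant theory \cite{weyl}, such a section is given by polynomials in $x,z,s,L$.
\end{proof}

From now until the end of Section \ref{sec:g1} we fix a symmetric formal solution, and we work towards a contradiction.
Note that $s$ has weight $1$ and $L$ has weight $0$.

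\begin{notation}
Let $v$ and $w$ be two more vectors of the same kind as $y$.
A prime denotes the derivative along $v$.
We put
\[p:=s'=(v,y),\qquad q:=p'=(v,v),\qquad L'=(\ell,v),\]
and we write $\equiv$ for equality modulo $q$.
The Euler operator in $y$ is $\mathsf E$.
\end{notation}
All our calculations follow from the rules $\nabla_ys=y$, $\nabla_yp=v$, $\nabla_yL=\ell$ and $\Box_ys=-10$, and from the vanishing of all terms that are quadratic in $\ell$.
The sign of $\Box_ys$ is due to $V$ being odd.
For example $\Box_y(s^2)=-16s$, $\Box_y(Ls^2)=-12Ls$ and $\Box F=-6t_0+\Box\Phi$.
The result is always a formal polynomial in the pairings of $y,v,w,\ell$.

\begin{lemma}
\label{independent}
Suppose that such a polynomial is homogeneous in each of $y,v,w,\ell$, has degree at most $1$ in $\ell$, and vanishes as a function.
If its total degree in the four vectors is at most $10$, then all its coefficients vanish.
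The same holds in total degree $12$ if the polynomial becomes formally zero when we put $w=v$.
\end{lemma}
\begin{proof}
We polarize and apply the second fundamental theorem for $\Sp(10)$ \cite{weyl}.
There is no relation between the complete contractions of at most $10$ vectors, and for $12$ vectors the only relation is the Pfaffian.
For vectors with odd coefficients the Pfaffian is the sum over all matchings with all signs positive.
It does not become formally zero when we put $w=v$.
\end{proof}
Every comparison of coefficients below takes place in total degree at most $10$, with one exception that we will point out.

\section{Reconstruction for genus~$0$}
We need three cases of the WDVV equation:
\begin{align}
\Phi''_x+q\Phi_{ttz}&=\br{\Phi_t',\Phi_t'}-\br{\Phi_{tt},\Phi''},\label{w1}\\
\Phi'_{tz}&=\Phi_{ts}\Phi_s'-\br{\Phi_t',\Phi_s},\label{w2}\\
\Phi_{xxa}-\Phi_{tza}&=\br{\Phi_{tx},\Phi_{ta}}-\br{\Phi_{tt},\Phi_{xa}}.\label{w3}
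\end{align}
The first is $(H\circ H,v\circ v)=(H\circ v,H\circ v)$.
The second is the coefficient of $(w,w)$ in $(H\circ v,w\circ w)=(H\circ w,v\circ w)$; here $\Phi_s$ is the derivative in $s$ with $L$ fixed.
The third is $(H\circ H,H^2\circ a)=(H\circ H^2,H\circ a)$ for $a=v$ or $a=H^3$, and the subscript $a$ is the derivative along $a$.

\begin{proposition}
\label{genus0}
There is a number $b$ such that
\[f_1=6z+\tfrac{15}2x^2-6xs+(\tfrac32+bL)s^2,\]
and such that at $x=z=0$ we have $f_{3,z}=0$ and
\[f_2=-\tfrac34bLs^4,\qquad f_{2,x}=3bLs^3,\qquad f_{2,xx}=(\tfrac{27}2-9bL)s^2,\qquad f_{2,z}=(\tfrac92-3bL)s^2.\]
\end{proposition}
\begin{proof}
In degree $1$ the right-hand sides of the three equations vanish.
From (\ref{w2}) we get $f'_{1,z}=0$, then from (\ref{w3}) we get $f'_{1,xx}=0$, and from (\ref{w1}) and (\ref{initial}) we get $f''_{1,x}=-6q$. So
\[f_1=6z+\tfrac{15}2x^2-6xs+P,\qquad P=(\tfrac c2+bL)s^2,\]
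for some numbers $b$ and $c$.
The degree $2$ part of (\ref{w1}) is
\begin{equation}
\label{f2x}
f''_{2,x}\equiv x(72p^2-27P''+6\mathsf EP'')+(\nabla_yP',\nabla_yP')-(\nabla_yP,\nabla_yP'')-12pP'+6sP''.
\end{equation}
Modulo $\theta$ and $x$ the right-hand side is $2c(c-3)sp^2$.
By Lemma \ref{geometry} the coefficient of $xs^3$ in $f_2$ is zero and $c$ is not, so $c=3$.
Now (\ref{f2x}) reads
\[f''_{2,x}\equiv x\big((\tfrac{27}2-9bL)s^2\big)''+3b(Ls^3)'',\]
which gives $f_{2,x}$ and $f_{2,xx}$.

In the rest of the proof we put $x=z=0$ after differentiating.
The degree $2$ part of (\ref{w2}) is
\[2f'_{2,z}=\big(9sp+6b(Ls^2)'\big)-\big(-9sp+12b(Ls^2)'\big),\]
which gives $f_{2,z}$.

By Lemma \ref{geometry} ii) we have $f_2=b_2Ls^4$ for some $b_2$.
We take the degree $3$ part of (\ref{w2}).
This is the one place where we are in total degree $12$.
Lemma \ref{independent} applies because the two sides of $(H\circ v,w\circ w)=(H\circ w,v\circ w)$ agree formally for $w=v$.
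At $t=0$ we find
\begin{align*}
3f'_{3,z}&=f_{1,s}f'_{2,s}+2f_{2,s}f'_{1,s}-\br{\Phi_1',\Phi_{2,s}}-2\br{\Phi_2',\Phi_{1,s}}\\
&=\big(12b_2+0-12b_2-(18b+24b_2)\big)L's^4\\
&\qquad+\big(36b_2+24b_2-(27b+72b_2)-(54b+96b_2)\big)Ls^3p\\
&=-3(3b+4b_2)(2L's^4+9Ls^3p).
\end{align*}
The left-hand side is a combination of $(s^4)'$ and $(Ls^4)'=L's^4+4Ls^3p$.
So both sides vanish.
\end{proof}

We also record an invariant of $X$ itself, which we need in Section \ref{sec:conics}.
\begin{lemma}
\label{fourteen}
The genus~$0$ degree~$2$ invariant of $X$ with a point and two lines as insertions is $14$.
\end{lemma}
\begin{proof}
Equation (\ref{w3}) for $X$ with $a=H^3$ gives $f_{2,xxz}=2\cdot18+15\cdot6=126$.
The classes of a line and a point are $\frac13H^2$ and $\frac13H^3$, so the invariant is $3\cdot126/27$.
\end{proof}

\section{Reconstruction for genus~$1$}
\label{sec:g1}
\begin{theorem}
\label{distortion}
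A symplectomorphism of the cubic threefold that acts trivially on cohomology has distortion zero.
\end{theorem}
\begin{proof}
If not, then there is a symmetric formal solution by (\ref{ell}) and Lemma \ref{symmetric}.
By Lemma \ref{geometry} iii) it has
\[g_1=L\big(\beta_1z+\tfrac12\beta_2x^2+\beta xs+\tfrac12\gamma s^2\big)\]
for some numbers $\beta_1,\beta_2,\beta,\gamma$.
We show in Lemma \ref{deg2} that $6\beta+b+6=0$, and in Lemma~\ref{deg3} that $\beta=-\frac32$ and $b=-3$.
This is a contradiction.
\end{proof}

It remains to prove the lemmas.
We apply (\ref{getzler}) to $U=\varepsilon H+v$, where $\varepsilon$ is $0$ or $1$.
We work modulo $q$ and put $x=z=t=0$ after differentiating.
We have
\[U\circ U\equiv\varepsilon H^2+\nabla D^2\Phi,\qquad (U\circ Y,Y_1)=(U\cup Y,Y_1)+\Phi(U,Y,Y_1).\]
The cup product contributes through
\[[A,B]:=(U\cup\nabla A,\nabla B)=A_z\,DB+\varepsilon A_xB_x+B_z\,DA.\]
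The gradient of the degree $0$ part of $G$ is the constant vector $-\frac12H^2+\ell$.
We write $N=-\frac12\partial_x+\partial_\ell$ for the derivative along it.

\begin{lemma}
\label{deg1}
We have $\beta_1=\beta_2=6$.
\end{lemma}
\begin{proof}
Take $U=H+v$. In degree $1$ we have $T_5=T_7=0$ and
\[T_1=3\beta_2L,\quad T_2=-4\beta_1(L+L'),\quad T_3=\tfrac{15}2+6(L+2L'),\quad T_4=12L'-6,\quad T_6=-\tfrac32.\]
Compare the coefficients of $L'$ and $L$.
\end{proof}

\begin{lemma}
\label{deg2}
We have $6\beta+b+6=0$.
\end{lemma}
\begin{proof}
We take $U=H+v$ and compute the coefficient of $Lp^2$ in degree $2$.
Since $L'$ is constant we may also work modulo $L'$.
Put $A_j:=D^j\Phi_1$ and $B_j:=D^j\Phi_2$.
By Proposition \ref{genus0} and Lemma \ref{deg1},
\begin{gather*}
A_j=(\tfrac32+bL)\big(s^2+2jsp+j(j-1)p^2\big),\quad A_{j,x}=-6(s+jp),\quad A_{j,xx}=15,\quad A_{j,z}=6,\\
\Box A_j=-(36+12bL)(s+jp),\qquad(\Box A_j)_x=90,\\
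G_1=\tfrac12\gamma Ls^2,\qquad G_{1,x}=\beta Ls,\qquad G_{1,xx}=G_{1,z}=6L.
\end{gather*}
The values of $B_j$ and its derivatives come from applying $(2+\partial_v)^j$ to the formulas of Proposition~\ref{genus0}.
The table lists the degree $2$ part of each term and, summand by summand, its coefficient of $Lp^2$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{lll}
\toprule
&\text{degree $2$ part}&\text{coefficient of }Lp^2\\
\midrule
T_1&3G_{2,xx}+6\br{A_2,G_{1,x}}&0+6(18+6\beta)\\
T_2&-4\big(DG_{2,z}+\br{A_{1,x},DG_1}+[A_2,DG_1]\big)&-4\big(0-(6\beta+6\gamma)+(54-12\beta+6\gamma)\big)\\
T_3&-\big(\br{A_{2,x},G_1}+NB_{2,x}+\br{NA_2,A_2}\big)&-(0+9b+27b)\\
T_4&2\big([A_3,G_1]-\frac12B_{3,z}+\br{NA_1,A_3}\big)&2(108+18b+27b)\\
T_5&\frac16\br{A_3,\Box A_1}&\frac16(-540b)\\
T_6&\frac1{24}\big(\br{A_4,\Box A_0}-6B_{4,z}\big)&\frac1{24}(-648b+864b)\\
T_7&-\frac14(\nabla^2A_2,\nabla^2A_2)&-\frac14(60b-336b+96b)\\
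\bottomrule
\end{array}
\]
The terms with $G_2$ do not contribute because they have degree at most $1$ in $v$.
The three numbers in the last row come from $2A_{2,tt}A_{2,xx}$, $4(\nabla_yA_{2,t},\nabla_yA_{2,x})$ and $(\nabla_y^2A_2,\nabla_y^2A_2)$.
The sum of the last column is $108\beta+18b+108$.
\end{proof}

\begin{lemma}
\label{deg3}
We have $\beta=-\frac32$ and $b=-3$.
\end{lemma}
\begin{proof}
We take $U=v$ and compute in degree $3$. We have
\[\Phi'_{1,x}=-6p,\qquad\Phi_1''\equiv3p^2+b(4L'sp+2Lp^2),\qquad\Phi_1'''\equiv6bL'p^2,\qquad\Phi_1''''\equiv0,\]
and the derivatives of these functions in $x$ and $z$ vanish.
The product $v\circ v$ has no degree $0$ part, and its degree $1$ part is $3p^2H^2+6pv$ modulo $\theta$.
So $G_3$ does not appear.
The function $\Phi_3$ only appears through $\Phi_{3,z}$, which is zero.
The function $G_2$ only appears in the product $\Phi_1'''G'_{2,z}$, and modulo $\theta$ we have $G_{2,z}=-\frac98s^2$ by Lemma \ref{geometry} iii).

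The functions $G_1$, $\Phi_1'''$, $\Phi_2$, $\Phi_{2,x}$ and $\Phi'''_{2,z}$ are divisible by $\theta$, and so is $\partial_\ell$.
After dropping the products of two of them we are left with
\begin{align*}
T_1&=3\big(9p^4G_{1,xx}+36p^3G'_{1,x}+36p^2G_1''\big),\\
T_2&=-4\big(\Phi_1'''G'_{2,z}+\Phi''_{2,z}G_1''+3p^2\br{\Phi'_{1,x},G_1'}+6p\br{\Phi_1'',G_1'}\big)=-4\big(\Phi_1'''G'_{2,z}+27p^2G_1''\big),\\
T_3&=-N\br{\Phi_1'',\Phi_2''}=\tfrac12\Phi_1''\Phi''_{2,xx}+3p\Phi'''_{2,x},\\
T_4&=2\br{N\Phi_2',\Phi_1'''}+2\br{N\Phi_1',\Phi_2'''}=-\Phi_1'''\Phi'_{2,xx}+6\big(p\Phi'''_{2,x}+\Phi_2''''\big),\\
T_5&=\tfrac16\br{\Phi_1''',\Box\Phi_2'}+\tfrac16\br{\Phi_2''',\Box\Phi_1'}=\tfrac23\Phi_1'''\Phi'_{2,xx}-6\big(p\Phi'''_{2,x}+\Phi_2''''\big),\\
T_6&=\tfrac1{24}\br{\Phi_2'''',\Box\Phi_1}=\tfrac1{24}\big((180-36\mathsf E)\Phi_2''''-36s\Phi''''_{2,x}\big)=-\tfrac32s\Phi''''_{2,x},\\
T_7&=-\tfrac12(\nabla^2\Phi_1'',\nabla^2\Phi_2'')=-\tfrac12\Phi_1''\Phi''_{2,xx}-6p\Phi'''_{2,x}-3\Phi_2''''.
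\end{align*}
Proposition \ref{genus0} gives
\begin{gather*}
\Phi_1''\Phi''_{2,xx}\equiv81p^4,\qquad\Phi_1'''\Phi'_{2,xx}\equiv162bL'sp^3,\qquad\Phi''''_{2,x}\equiv72bL'p^3,\\
p\Phi'''_{2,x}\equiv b(54L'sp^3+18Lp^4),\qquad\Phi_2''''\equiv-b(72L'sp^3+18Lp^4).
\end{gather*}
The terms without $\theta$ cancel, and the other coefficients are
\[
\begin{array}{lccccccc}
\toprule
&T_1&T_2&T_3&T_4&T_5&T_6&T_7\\
\midrule
L'sp^3&108\beta+216\gamma&54b-216\gamma&162b&-270b&216b&-108b&-108b\\
Lp^4&162+108\beta+108\gamma&-108\gamma&54b&0&0&0&-54b\\
\bottomrule
\end{array}
\]
So $108\beta-54b=0$ and $162+108\beta=0$.
\end{proof}

\section{Conics and a mapping class of finite order}
\label{sec:conics}
The distortion vanishes on the finite group $K$, so we need a second obstruction.
\begin{theorem}
\label{torsion}
There is an element of $K$ that is not homotopic to a symplectomorphism.
\end{theorem}

Let $Y$ be a space with a map to $\PP^\infty$.
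We write $H$ for the generator of $H^2(\PP^\infty)$ and for its pullbacks, and $H^*(\PP^\infty,Y)$ for the relative cohomology of the map.
The Steenrod power $\St$ satisfies $\St(H^2)=2H^4$.

\begin{definition}
A \emph{lift} on $Y$ is a class $u\in H^4(\PP^\infty,Y)$ that maps to $H^2\in H^4(\PP^\infty)$.
We define $\Theta(u)\in H^7(Y)$ to be the unique class whose coboundary is $\St u-2H^2u$.
\end{definition}
The class $\Theta(u)$ commutes with pullback along maps to $Y$.

\begin{proof}[Proof of Theorem \ref{torsion}]
By Lemma \ref{pinch} there is an element of $K$ whose mapping torus has a lift $u$ with $\Theta(u)\neq0$.
Homotopic maps have homotopy equivalent mapping tori.
By Lemma \ref{vanishing} the mapping torus of a symplectomorphism has no such lift.
\end{proof}

\begin{lemma}
\label{pinch}
There is an element of $K$ whose mapping torus has a lift $u$ with $\Theta(u)\neq0$.
\end{lemma}
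\begin{proof}
Let $\chi\in\pi_6(X)$ be the composite $S^6\to S^3\to S^2\to X$ of an element $\alpha_1$ of order $3$, the Hopf map, and a generator of $\pi_2(X)$.
Let $h:X\to X\vee S^6\to X$ be the map that pinches off a disc and then applies $\mathrm{id}\vee\chi$.
Then $h^3\simeq\mathrm{id}$, and $h$ acts trivially on cohomology and on $\pi_3$.

We first find a lift on the mapping torus $M_h$.
Let $X'=X\cup_\chi e^7$.
The new cell gives a homotopy from the inclusion $i:X\to X'$ to $i\circ h$.
This defines a map $M_h\to X'$ that is an isomorphism on $H^7$.
Since $H^2$ is three times an integral class, there is a lift $u$ on $X'$.
We pull it back to $S^3\cup_{\alpha_1}e^7$, where the map to $\PP^\infty$ is nullhomotopic.
There it is the coboundary of a class $u_3$ of degree $3$.
This class is nonzero, because the Hopf map bounds the top cell of $\PP^2$ and $H^2$ evaluates to $1$ on $\PP^2$.
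So $\Theta(u)$ pulls back to $\St u_3$, which is nonzero because $\St$ detects $\alpha_1$.
Hence $\Theta(u)$ is nonzero on $X'$ and on $M_h$.

Next we show that $h$ is homotopic to a diffeomorphism.
The surgery obstruction group $L_7(\Z)$ is zero, so by the surgery exact sequence \cite{wall} it suffices to show that the normal invariant $\nu(h)\in[X,G/O]$ is zero.
The groups $\pi_i(G/O)$ for $1\leq i\leq6$ are $0,\Z/2,0,\Z,0,\Z/2$.
It follows that $[X,G/O]$ has no $3$-torsion.
It also follows that every map $X\to G/O$ kills $\chi$, so that $h$ acts trivially on $[X,G/O]$.
The composition formula $\nu(h_1h_2)=\nu(h_1)+(h_1^{-1})^*\nu(h_2)$ now gives $3\nu(h)=\nu(h^3)=0$.
So $\nu(h)=0$, and $h$ is homotopic to some $g\in\SMCG$.

Finally we correct $g$.
Every element of $\MCG$ acts trivially on $\pi_2(X)$ and can be chosen to fix the disc, so it commutes with $h$ up to homotopy.
Let $I\subset\SMCG$ consist of the classes that are homotopic to the identity.
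Its image under $\frac14\Delta$ is invariant under $\Sp(10,\Z)$, so it is $nH^3(X,\Z)$ for some $n\geq0$.
The class of $\frac14\Delta(g)$ modulo $n$ is fixed by $\Sp(10,\Z)$, so it is zero.
Therefore $gI$ meets $K$.
\end{proof}

A family of conics over a compact metrizable space $B$ is a subspace $C\subset\PP(E)$, where $E$ is a complex vector bundle of rank $3$, cut out by a nowhere vanishing quadratic form with values in a line bundle $A$.
Write $\pi:C\to B$ for the projection.
Multiplication by the localized first Chern class of $\mathcal O(2)\otimes A$, followed by integration over the fibers of $\PP(E)$, defines $\pi_*:H^k(C)\to H^{k-2}(B)$.

\begin{lemma}
\label{conicbundle}
Let $C\to\PP^\infty$ classify $\mathcal O(1)$. Then $\pi_*\Theta(u)=0$ for every lift $u$ on $C$.
\end{lemma}
\begin{proof}
Using a mapping cylinder, we regard $B$ as a closed subspace of a classifying space $\mathcal B\simeq BU(3)\times BU(1)$ for $E$ and $A$.
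Let $\rho:W\to\mathcal B$ be the universal bundle of lines in $E$, so that $W|_B=\PP(E)$.
We pull $u$ back to $H^4(W,C)$.
The equation of $C$ lifts $e:=2H+c_1(A)$ to a class $\tau\in H^2(W,\PP(E)\setminus C)$.
The formula $\pi_*(\cdot)=\rho_*(\tau\cup\cdot)$ then also defines maps
\[H^k(W,C)\to H^{k-2}(\mathcal B,B),\qquad H^k(W)\to H^{k-2}(\mathcal B),\]
which are compatible with the long exact sequences.
Since $H^5(\mathcal B)=0$, it is enough to show that $\pi_*(\St u-2H^2u)$ vanishes in $H^6(\mathcal B,B)$.

Let $e_1,e_2,e_3$ be the Chern roots of $E$, and put $\kappa:=\sum_i(H+e_i)^2$, the first Pontryagin class of the relative tangent bundle of $\rho$.
The Wu formula says that $\St\rho_*(\cdot)=\rho_*\big((\St-\kappa)(\cdot)\big)$.
Together with $\St\tau=e^2\tau$ it gives
\[\St\pi_*u=\pi_*\big(\St u+(e^2-\kappa)u\big).\]
The class $\pi_*u$ has degree $2$, and its image in $H^2(\mathcal B)$ is $m:=\pi_*H^2=c_1(A)-2c_1(E)$.
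So $\St\pi_*u=(\pi_*u)^3=m^2\pi_*u$, and
\[\pi_*(\St u-2H^2u)=\pi_*(\xi u),\qquad\xi:=m^2+\kappa-e^2-2H^2.\]
Expanding modulo $3$ we find
\[\xi=2c_1(E)^2-2c_2(E)-c_1(A)c_1(E)-mH=\pi_*(H^3)-\pi_*(H^2)H.\]
Therefore
\[\pi_*(\xi u)=\pi_*(H^3)\,\pi_*(u)-\pi_*(H^2)\,\pi_*(Hu).\]
A product of two relative classes does not change when one factor is replaced by its image in absolute cohomology.
So both terms equal $\pi_*(Hu)\,\pi_*(u)$, and they cancel.
\end{proof}

\begin{lemma}
\label{vanishing}
Let $M$ be the mapping torus of a symplectomorphism that acts trivially on cohomology.
Then $\Theta(u)=0$ for every lift $u$ on $M$.
\end{lemma}
\begin{proof}
Choose disjoint closed oriented $3$-dimensional submanifolds $Z_0,Z_\infty\subset M$ that meet a fiber in the class of a line.
Choose a $5$-dimensional submanifold $Z_1$ that is dual to $H$ and transverse to both.
Let $J_\zeta$, for $\zeta\in\PP^1$, be a generic family of compatible almost complex structures on the fibers of $M$.
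Let $B^\circ$ be the space of maps of degree $2$ from $\PP^1$ to a fiber that are holomorphic for this domain-dependent structure and send $i$ to $Z_i$ for $i=0,1,\infty$.
It is an oriented manifold of real dimension $15-4-2-4=5$.
Let $B$ be its compactification by stable maps with one parametrized component.

All maps in $B$ are simple.
Indeed, a map that is not simple is constant on the parametrized component, and has a single bubble tree, attached at some $\zeta$, whose image is a $J_\zeta$-holomorphic line.
As $Z_0$ and $Z_\infty$ are disjoint, $\zeta$ is $0$ or $\infty$, say $\infty$.
Then the line meets both $Z_\infty$ and the $1$-manifold $Z_0\cap Z_1$.
Such lines form a manifold of dimension $5-2-4<0$.

By the transversality theory of simple stable maps \cite[Chapter 6]{ms}, applied with one parameter, $B\setminus B^\circ$ is a finite union of manifolds of dimension at most $3$.
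So $H^5(B)=H^5_c(B^\circ)$, and $B$ has a fundamental class.
Simple maps have no automorphisms, so there is a universal curve over $B$.
We forget its markings and contract its constant components.
This gives a family $\pi:C\to B$ with an evaluation map $\mathrm{ev}:C\to M$.
Each fiber is a sphere of degree $2$ or a union of two spheres of degree $1$.
The anticanonical embedding makes $C\subset\PP(E)$ a family of conics.
The integral classes $\mathrm{ev}^*H$ and $c_1(\mathcal O(1))$ agree on every fiber, and the fibers are simply connected, so the difference comes from $B$.
After twisting $E$ by a line bundle they are equal.

Now Lemma \ref{conicbundle} gives $\pi_*\mathrm{ev}^*\Theta(u)=0$.
On the other hand, let $o\in H^7(M)$ be dual to a general point.
Then $\int_B\pi_*\mathrm{ev}^*o$ is the signed count of the maps in $B^\circ$ that pass through this point, and these lie in a single fiber.
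Up to sign it is the degree $2$ invariant of $X$ with a point, two lines and $H$ as insertions.
This is $28$ by Lemma \ref{fourteen} and the divisor equation.
Since $28$ is prime to $3$, the map $\pi_*\mathrm{ev}^*$ is injective on $H^7(M)$.
\end{proof}

\section{The image of the symplectic mapping class group}
\begin{theorem}
\label{main}
The groups $\pi_1(\mathcal U_3)$ and $\pi_0\Symp(X_3)$ have the same image in $\pi_0\Diff^+(X_3)$.
\end{theorem}
\begin{proof}
Let $\mathcal S$ be the image of $\pi_0\Symp(X)$. It contains $\Mon$.
Choose a normal subgroup $\Gamma\subset\Sp(10,\Z)$ of finite index that lies in the image of $\Mon$, and let $\mathcal S_\Gamma$ be its preimage in $\mathcal S$.
Every element of $\mathcal S_\Gamma$ is the product of an element of $\Mon$ and an element of $\mathcal S$ that acts trivially on cohomology.
So $\delta$ vanishes on $\mathcal S_\Gamma$, by Theorems \ref{topology} and \ref{distortion}.

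A crossed homomorphism that vanishes on a normal subgroup takes its values in the invariants of that subgroup.
The group $\Gamma$ has no nonzero invariants in $H^3(X,\Z)$, so $\delta$ vanishes on $\mathcal S$.
This shows that
\[\Mon\subset\mathcal S\subset\Stab.\]
The group $\Stab$ contains $K$, and by Theorem \ref{torsion} the group $\mathcal S$ does not.
Since $\Mon$ has index $3$ in $\Stab$, we conclude that $\mathcal S=\Mon$.
\end{proof}

In particular every symplectomorphism of $X$ preserves $\mu$.
We end with a consequence for the space of symplectic forms.

\begin{corollary}
The cubic threefold carries infinitely many cohomologous symplectic forms that are homotopic as nondegenerate forms, and no two of which are joined by a path of symplectic forms.
\end{corollary}
\begin{proof}
Take $f\in\SMCG$ with $\Delta(f)\neq0$ and consider the forms $(f^k)^*\omega$.
They are homotopic as nondegenerate forms, because $\MCG$ preserves the homotopy class of the almost complex structure \cite{rw}.
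Suppose that the forms for $j$ and $k$ are joined by a path of symplectic forms.
Since $b_2(X)=1$ we can rescale the path to have constant cohomology class.
By Moser's theorem $f^{k-j}$ is then isotopic to a symplectomorphism, and Theorem \ref{distortion} gives $j=k$.
\end{proof}

\end{document}
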